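# Equipartition of energy at arbitrarily small specific energy in rectangular lattices with nearest-neighbour interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Fermi–Pasta–Ulam chain and its analogues in higher dimension, including the two-dimensional electrical transmission lattice. For every sufficiently small specific energy $\epsilon$ and every sufficiently large lattice we construct solutions which start on low-frequency modes only, with almost all the energy in a single mode, and which approach equipartition, to any prescribed accuracy, in a time of order $\epsilon^{-1}$. Their local statistics is then close to the thermal one. More generally, any two energy spectra are joined by an orbit, up to an arbitrarily small error. No constant depends on the number of sites, so the results hold in the thermodynamic limit. The proof uses a finite network of four-wave resonances, which chirped wave trains cross one after the other.

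## 1. Introduction

This paper concerns the transfer of energy among the normal modes of anharmonic lattices with periodic boundary conditions. We prove that a packet of low-frequency modes can relax to equipartition, however small the specific energy is.

Fermi, Pasta and Ulam [FPU] gave the energy of a chain to one long wave and expected it to spread evenly over all modes. It stayed in a few of them. Whether this behaviour survives when the number $N$ of sites tends to infinity at fixed specific energy $\epsilon$ is the main question of the subject; see the survey [BCM].

Most rigorous results are lower bounds on the lifetime of the packet. Bambusi and Ponno [BP1] and Bambusi and Maspero [BM] treat chains with $\epsilon\sim N^{-4}$. Gallone and Pasquali [GP], whose paper is our starting point, prove metastability for anisotropic two-dimensional lattices, again with $\epsilon\to0$ as $N\to\infty$. Recently Bambusi and Ponno [BP2] reached a small total energy $E$, independent of $N$, and times slightly shorter than $E^{-1}$. For data in thermal equilibrium, the Toda integrals are adiabatic invariants up to times slightly shorter than $\epsilon^{-1}$ [GMMP].

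Much less is known about the destruction of the packet. Simulations indicate that large chains do reach equipartition [BeP], and that triangular lattices reach it faster [BG]. Benettin and Gradenigo, in a passage quoted in [GP], ask whether square lattices behave differently. Arnold diffusion has been constructed in lattices of pendula with suitably chosen couplings [KLS, GG], and [KLS] mentions the existence of FPU solutions with energy transfer as an open problem. Pasquali [P] proves a partial transfer to higher modes for the Klein–Gordon lattice, within the continuous approximation. The rigorous work on the wave kinetic equation for the chain (see [VW] and [BCM]) does not, to our knowledge, reach the relaxation to equilibrium. We know of no earlier proof that even one small-amplitude FPU orbit leads from a low-frequency packet to equipartition.

We construct such orbits in every dimension. The following points describe the scope of the result.

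i. The Hamiltonian is given, and we do not perturb it. The original $\alpha$ and $\beta$ chains are covered, and so is every nonlinear electrical transmission lattice (ETL) of [GP].

ii. The specific energy is small and fixed, and the lattice is arbitrarily large. Hence there is no threshold in $\epsilon$ below which all low-frequency packets of a given width persist.

iii. The time-scale $\epsilon^{-1}$ is optimal for solutions of amplitude $O(\sqrt\epsilon)$ (Proposition 2.3).

iv. The initial data are specially prepared. We prove nothing about typical data, or about the datum with exactly one excited mode. The width of the packet is arbitrarily small but does not shrink with $\epsilon$, so there is no conflict with [BP1, GP].

The proof has four steps. A duality argument first writes the difference of two spectra as a finite sum of four-phonon collisions. We then realize these collisions by a finite network of waves with no other resonances. Next we give the waves quadratic phases (*chirps*), so that each collision is resonant only around a prescribed time and converts one wave almost completely. Finally we show that the lattice follows the resulting solution of the resonant normal form.

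Several ingredients have precedents. Cascades along a finite resonant set go back to Colliander, Keel, Staffilani, Takaoka and Tao [CKSTT]. Complete conversion by slow passage through a resonance is known in physics as autoresonance [F, YF]. The duality argument needs the classification of collisional invariants, for which see [Sp, LS]; we prove the version that we use. Amplitude equations for lattices were justified in [Gi, Sc], and the low-frequency weight in Appendix B is a variant of Schneider's.

Section 2 contains the statements. Networks are introduced in Section 3 and constructed in Section 4. Section 5 studies their dynamics, and Section 6 returns to the lattice and proves the theorems. Three technical proofs are deferred to the appendices.

*Notation.* We set $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ and $\mathbb T^d_*=\mathbb T^d\setminus\{0\}$. The distance of $k\in\mathbb T^d$ from $0$ is $|k|$, and $[k]$ is the Dirac mass at $k$. For two measures, $\operatorname{dist}(\mathsf m,\mathsf m')$ is the supremum of $|\int\varphi\,d(\mathsf m-\mathsf m')|$ over the $1$-Lipschitz functions with $|\varphi|\le1$.

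## 2. Main Results

Let $d\ge1$ and $\Lambda=\prod_{i=1}^d\mathbb Z/N_i\mathbb Z$, and let $\Delta_1$ be the nearest-neighbour Laplacian. We consider

$$H(Q,P)=\sum_{x\in\Lambda}\Big(-\tfrac12P_x(\Delta_1P)_x+V(Q_x)\Big),\qquad V(Q)=\frac{Q^2}2+\alpha\frac{Q^3}3+\beta\frac{Q^4}4+O(Q^5),$$

with $V$ real analytic near $0$ and $\sum_xQ_x=0$. The equations of motion are

$$\dot Q=-\Delta_1P,\qquad \dot P=-V'(Q).\tag{2.1}$$

For $d=2$ this is the ETL lattice of [GP]. For $d=1$ it is the FPU chain, with elongations $Q_x$ and momenta $P_{x-1}-P_x$. The specific energy is $\epsilon=H/|\Lambda|$. Our only assumption is

**(NL)** $\quad3\beta\ne2\alpha^2$ if $d=1$, and $(\alpha,\beta)\neq(0,0)$ if $d\ge2$.

The case excluded for $d=1$ is the one in which $V$ agrees to fourth order with the potential of an integrable chain, Toda or harmonic.

We write $g_x=\sum_{k\in\Lambda^*}\hat g(k)e^{ik\cdot x}$, where $\Lambda^*\subset\mathbb T^d$ is the dual lattice. We use the algebra norm $\|g\|=\sum_k|\hat g(k)|$, which dominates $\sup|g|$. Put

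$$\omega(k)=\Big(4\sum_i\sin^2\frac{k_i}2\Big)^{1/2},\qquad u=\tfrac12\big(Q+i\omega(D)P\big),\qquad f(Q)=V'(Q)-Q,$$

where $\omega(D)$ is the Fourier multiplier with symbol $\omega$. Then (2.1) becomes

$$i\dot u=\omega(D)\Big(u+\tfrac12f(u+\bar u)\Big).\tag{2.2}$$

The specific energy of the travelling mode $k$ and the *energy spectrum* are

$$\mathcal E_k=2|\hat u(k)|^2,\qquad \mathsf e(t)=\epsilon^{-1}\sum_k\mathcal E_k(t)\,[k].$$

Up to normalization, the mode energy of [GP] is $(\mathcal E_k+\mathcal E_{-k})/2$. Equipartition means that $\mathsf e$ is close to the normalized Lebesgue measure $\mathrm{Leb}$.

A *local observable* is a bounded Lipschitz function $F$ of finitely many of the variables $Q_y$ and $P_{y+e_i}-P_y$. We denote by $\overline F(t)$ its average over all translates of $\epsilon^{-1/2}(Q(t),P(t))$. We denote by $\langle F\rangle$ its expectation in the Gibbs state of the harmonic lattice $\mathbb Z^d$ at unit temperature. In this state the $Q_y$ are independent standard Gaussians. The differences of $P$ form an independent centred Gaussian field, with spectral density $(e^{ik_i}-1)(e^{-ik_l}-1)/\omega(k)^2$.

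**Theorem 2.1.** *Assume (NL). Fix $0<\delta<1$, $M>1$ and a finite set $\mathcal F$ of local observables. There are positive constants $T$, $C_0$ and $\epsilon_0$ with the following property. If $0<\epsilon<\epsilon_0$ and $\min_iN_i\ge\epsilon^{-3/2}$, then (2.1) has a solution of specific energy $\epsilon$ such that*

$$\|u(t)\|\le C_0\sqrt\epsilon\qquad\text{for }0\le t\le MT/\epsilon,\tag{2.3}$$

*and*

1. *$\mathcal E_k(0)=0$ for all $|k|\ge\delta$, and $\mathcal E_{k_0}(0)\ge(1-\delta)\epsilon$ for one mode $k_0$;*
2. *$\operatorname{dist}(\mathsf e(t),\mathrm{Leb})<\delta$ for $T/\epsilon\le t\le MT/\epsilon$;*
3. *$|\overline F(t)-\langle F\rangle|<\delta$ for the same times and all $F\in\mathcal F$.*

The same construction joins arbitrary spectra.

**Theorem 2.2.** *Assume (NL). Fix $0<\delta<1$, $M>1$ and two probability measures $\mathsf m_0,\mathsf m_1$ on $\mathbb T^d$. There are positive constants $T$, $C_0$ and $\epsilon_0$ such that, if $0<\epsilon<\epsilon_0$ and $\min_iN_i\ge\epsilon^{-3/2}$, then (2.1) has a solution of specific energy $\epsilon$ satisfying (2.3) and*

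$$\operatorname{dist}(\mathsf e(0),\mathsf m_0)<\delta,\qquad\operatorname{dist}(\mathsf e(t),\mathsf m_1)<\delta\quad\text{for }T/\epsilon\le t\le MT/\epsilon .$$

Under the bound (2.3), no such transition can occur in a time $o(\epsilon^{-1})$. This follows from the next proposition, proved in Appendix C.

**Proposition 2.3.** *Let $\varphi\in C^\infty(\mathbb T^d)$ be constant near $0$. There are $A_0,C>0$, independent of $\Lambda$, such that every nonzero solution with $\|u\|\le A\le A_0$ on $[0,t]$ satisfies*

$$\Big|\int\varphi\,d\mathsf e(t)-\int\varphi\,d\mathsf e(0)\Big|\le C(A+A^2t).$$

**Remark 2.4.** No relation among the sides $N_i$ is required. We do not estimate the dependence of $T$, $C_0$ and $\epsilon_0$ on $\delta$.

## 3. Resonant networks

### 3.1. The dispersion relation

The group velocity $v=\nabla\omega$ is analytic on the connected set $\mathbb T^d_*$ and is not constant on any open subset. From $1-|v|^2=\sum_i\sin^4(k_i/2)/\sum_i\sin^2(k_i/2)$ we get

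$$\frac{\omega^2}{4d}\le1-|v|^2\le\frac{\omega^2}4.\tag{3.1}$$

**Lemma 3.1.** *If $k,l\in\mathbb T^d_*$, then $\omega(k+l)<\omega(k)+\omega(l)$. Moreover, if $k_1+k_2+k_3=0$ and $\max_i\omega(k_i)\ge\eta>0$, then*

$$|\omega(k_1)\pm\omega(k_2)\pm\omega(k_3)|\ge c_\eta\min_i\omega(k_i),\qquad c_\eta>0.\tag{3.2}$$

*Proof.* The number $\omega(k-k')$ is the Euclidean distance between $(e^{ik_i})_i$ and $(e^{ik_i'})_i$ in $\mathbb C^d$. A product of circles contains no three distinct collinear points, which proves the first claim. By compactness, (3.2) follows when no $k_i$ is small. If $k_3$ is small, then $k_1$ and $k_2$ are away from $0$. Hence $|\omega(k_1)-\omega(k_2)|\le(1-c)|k_3|$ by (3.1), while $\omega(k_3)/|k_3|\to1$. ∎

### 3.2. Networks

**Definition 3.2.** A *network* consists of a finite set $\mathcal J$ of *waves*, some of which are called *reservoirs*, and a finite set of *collisions*. Each wave has a wave vector $k_j\in\mathbb T^d_*$, and we put $\omega_j=\omega(k_j)$, $v_j=v(k_j)$ and $\zeta_j=(k_j,\omega_j)$. A collision is a quadruple $q=(q_1,q_2;q_3,q_4)$ of waves. We set $\sigma_{qj}=1$ for $j=q_1,q_2$, $\sigma_{qj}=-1$ for $j=q_3,q_4$, and $\sigma_{qj}=0$ otherwise. We require

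$$\sum_j\sigma_{qj}k_j=0,\qquad\sum_j\sigma_{qj}\omega_j=0\qquad\text{for all }q,\tag{3.3}$$

and the following conditions.

- **(N1)** Each collision contains at most one reservoir, and its four velocities are distinct.
- **(N2)** A wave which is not a reservoir belongs to at most two collisions. If it belongs to two, regard it as an edge joining them. The resulting multigraph is a forest.
- **(N3)** No reservoir occurs twice in the same tree of this forest.

The network is *nonresonant* if, for $m\in\mathbb Z^{\mathcal J}\setminus\{0\}$ and $(K,\Omega)=\sum_jm_j\zeta_j$:

- **(R1)** $K\ne0$ whenever $|m|_1\le3$ or $m$ is supported on the reservoirs;
- **(R2)** if $|m|_1=3$ and $|\Omega|=\omega(K)$, then $m$ is obtained from some $\pm(\sigma_{qj})_j$ by setting one entry to zero.

Let $\mathcal R$ be the set of quadruples in $(\mathbb T^d_*)^4$ with $\zeta_1+\zeta_2=\zeta_3+\zeta_4$ and $\{k_1,k_2\}\cap\{k_3,k_4\}=\emptyset$, whose velocities are not all equal. It is an analytic manifold.

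**Lemma 3.3.** *Near the wave vectors of a given network, the solutions of (3.3) form a manifold $\mathcal M$. For each $q$, the map $\mathcal M\to\mathcal R$ given by the wave vectors of $q$ is a submersion. Nonresonant networks are dense in $\mathcal M$.*

*Proof.* A linear combination of the differentials of (3.3) is a covector with components

$$\theta_j=\sum_q\sigma_{qj}(x_q+t_qv_j),\qquad x_q\in\mathbb R^d,\ t_q\in\mathbb R.\tag{3.4}$$

Call $q$ active if $(x_q,t_q)\ne0$. By (N1), $x_q+t_qv_j$ is then nonzero for at least three waves of $q$.

Consider a connected component of the set of active collisions, with $r$ vertices and $r-1$ edges. At least $3r-2(r-1)=r+2$ of its nonzero contributions belong to waves which are not among these edges. These waves are distinct by (N2) and (N3). At most $r$ of them are reservoirs, and the others belong to no further active collision. Therefore

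$(*)$ *each component contains at least two waves which are not reservoirs and have $\theta_j\neq0$, and different components give different waves.*

In particular, if $\theta$ vanishes outside the reservoirs, then no collision is active. So $\mathcal M$ is a manifold, and the map to the wave vectors of the reservoirs is a submersion. If $\theta$ is supported in $q$, remove the contribution of $q$ from (3.4). A remaining component would share two edges with $q$, against (N2). This proves the statement on $\mathcal R$.

Suppose now that $\theta\ne0$ has at most three nonzero entries. By $(*)$ there is only one component. Its contributions at the reservoirs then cannot cancel, so $r+2\le3$. Thus, for some $q$, some wave $l$ of $q$ and some $t\ne0$,

$$\theta_j=t\,\sigma_{qj}(v_j-v_l).\tag{3.5}$$

This covector has exactly three nonzero entries. Hence every map $(k_i,k_j)$ with $i\ne j$ is a submersion on $\mathcal M$, and on a dense open set all the velocities $v_j$ are distinct. We work on this set.

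Let $0<|m|_1\le3$ and $e\in\mathbb R^d\setminus\{0\}$. The differential of $e\cdot K$ is $(m_je)_j$. If it had the form (3.5), two of the three signs $m_j\sigma_{qj}$ would agree, and two velocities would coincide. So $\{K=0\}$ is nowhere dense. The same holds for $m$ supported on the reservoirs, by the submersion property.

Finally let $|m|_1=3$ and $K\ne0$. The differential of $\Omega\mp\omega(K)$ is $(m_j(v_j-v_*))_j$, where $v_*=\pm v(K)$. Suppose that it has the form (3.4) at a zero of this function.

- If the covector is zero, then $m$ has a single nonzero entry. This is impossible, because $\omega(3k)<3\omega(k)$.
- Otherwise (3.5) gives $s_j(v_j-v_*)=t(v_j-v_l)$ for three waves, where $s_j=m_j\sigma_{qj}=\pm1$. Two of these signs are equal, say to $s$. Subtracting their equations gives $t=s$, hence $v_*=v_l$, and the third sign equals $s$ too.

So, unless $m$ is as in (R2), the zero set is nowhere dense. Baire's theorem concludes the proof. ∎

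### 3.3. The normal form equation

Let $\mathcal G(K,\Omega)=\omega(K)^2/(\omega(K)^2-\Omega^2)$. For a quadruple in $\mathcal R$, and for waves with $k_j\ne k_l$, define

$$\begin{aligned}\Gamma&=6\beta-4\alpha^2\big[\mathcal G(\zeta_1+\zeta_2)+\mathcal G(\zeta_1-\zeta_3)+\mathcal G(\zeta_1-\zeta_4)\big],\\ T_{jl}&=6\beta-4\alpha^2\big[\mathcal G(\zeta_j+\zeta_l)+\mathcal G(\zeta_j-\zeta_l)\big],\qquad T_{jj}=3\beta-2\alpha^2\mathcal G(2\zeta_j).\end{aligned}\tag{3.6}$$

The denominators do not vanish, by Lemma 3.1. For $a\in\mathbb C^{\mathcal J}$ we call $n_j=|a_j|^2$ the *action* of the wave $j$, and $\omega_jn_j$ its *energy*. Put

$$Z(n)=\frac18\sum_{j,l}\omega_j\omega_lT_{jl}n_jn_l,\qquad g_q=\frac{\Gamma_q}4\sqrt{\omega_{q_1}\omega_{q_2}\omega_{q_3}\omega_{q_4}},\qquad\gamma_q=\frac14\sum_{j,l\in q}\sigma_{qj}\sigma_{ql}\omega_j\omega_lT_{jl},$$

$$\mathsf H(a)=Z(n)+\sum_q2g_q\operatorname{Re}(a_{q_1}a_{q_2}\bar a_{q_3}\bar a_{q_4}).$$

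The number $\gamma_q$ is the second derivative of $Z$ in the direction $(\sigma_{qj})_j$. Both $g_q$ and $\gamma_q$ are continuous functions of the four wave vectors of $q$ alone.

As we show in Section 6, the resonant normal form associated with a nonresonant network is

$$\begin{cases}i(\partial_\tau+v_j\cdot\nabla_X)a_j=\dfrac{\partial\mathsf H}{\partial\bar a_j}+\alpha\omega_j(w+\bar w)a_j,\\[2mm] i\partial_\tau w=|D_X|\Big(w+\dfrac\alpha2\sum_j\omega_j|a_j|^2\Big).\end{cases}\tag{3.7}$$

The function $w$ describes the long waves generated by the quadratic nonlinearity.

**Definition 3.4.** An action vector $n$ is *ready* for the collision $q$ if

$$n_{q_1}>n_{q_2}>0,\qquad n_{q_3}>0,\qquad n_{q_4}=0,\qquad4g_q^2\max(n_{q_1},n_{q_3})>\gamma_q^2\,n_{q_2}.$$

We then set $(\mathcal T_qn)_j=n_j-\sigma_{qj}n_{q_2}$. This is the outcome of a collision which empties the second wave.

## 4. Application to the lattice: a network joining two spectra

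### 4.1. Links

A *link* is an ordered pair $(h,k)$ in $\mathbb T^d_*$ such that $\rho=k-h$ satisfies $0<|\rho|<(\omega(h)+\omega(k))/(8d)$. Since $\omega$ is $1$-Lipschitz, this implies

$$|\rho|<\tfrac12,\qquad|\rho|<\frac{\min(\omega(h),\omega(k))}{3d}.\tag{4.1}$$

The function $\omega(s\rho)-\omega((1-s)\rho)$ has positive derivative on $(0,1)$ and goes from $-\omega(\rho)$ to $\omega(\rho)$. By Lemma 3.1 there is a unique $s\in(0,1)$ such that $p=s\rho$ and $p'=-(1-s)\rho$ satisfy

$$h+p=k+p',\qquad\omega(h)+\omega(p)=\omega(k)+\omega(p').$$

We call $p,p'$ the *soft waves* of the link. They depend analytically on $(h,k)$, and they are exchanged when the link is reversed.

By (3.1) and (4.1), $|v(p)|$ and $|v(p')|$ are larger than $|v(h)|$ and $|v(k)|$. Also $\rho\cdot v(p)>0>\rho\cdot v(p')$. Thus $(h,p;k,p')\in\mathcal R$, and its four velocities are distinct as soon as $v(h)\ne v(k)$.

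**Lemma 4.1.** *Under (NL), the set $\{\Gamma=0\}$ is nowhere dense in a neighbourhood in $\mathcal R$ of any link.*

*Proof.* For fixed $k$, the admissible $\rho$ form a punctured star-shaped set. Hence the set of links is connected if $d\ge2$. If $d=1$ it has two components, according to the sign of $\rho$. By analyticity it suffices to find a link with $\Gamma\ne0$ in each component.

Take $h=\pi e_1-te_i$ and $k=\pi e_1+te_i$, with $t\ne0$ small. Then $p=-p'=te_i$. With $\varpi=\omega(p)$, the bracket in $\Gamma$ equals

$$1+\frac4{4-(\omega(h)+\varpi)^2}+\frac4{4-(\omega(h)-\varpi)^2}.$$

For $i=1$ we have $\omega(h)^2=4-\varpi^2$, and $\Gamma=6\beta-4\alpha^2$. For $i=2$ we have $\omega(h)^2=4+\varpi^2$, and $\Gamma=6\beta-8\alpha^2$. These two values vanish together only if $\alpha=\beta=0$. ∎

The *move* of a link is the signed measure $[k]+[p']-[h]-[p]$.

**Lemma 4.2.** *Let $\nu_0,\nu_1$ be finitely supported positive measures on $\mathbb T^d_*$ with $\int\omega\,d\nu_0=\int\omega\,d\nu_1$, and let $\delta>0$. There are finitely supported nonnegative measures $\pi_0,\pi_1$ on $\{0<|k|<\delta\}$, with $\int\omega\,d\pi_i<\delta$, such that $(\nu_1+\pi_1)-(\nu_0+\pi_0)$ is a finite combination of moves with positive coefficients.*

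*Proof. Step 1: invariants.* Suppose that, for every link, the real function $\psi$ satisfies

$$|\psi(k)-\psi(h)|\le|\rho|,\qquad\psi(k)-\psi(h)=\psi(p)-\psi(p').\tag{4.2}$$

We claim that $\psi$ is a linear combination of $1$ and $\omega$.

The function $\psi$ extends to a Lipschitz function on $\mathbb T^d$. This is clear for $d\geq2$. For $d=1$, the two one-sided limits at $0$ agree, as one sees by letting $k\to h$ in (4.2). We may assume $\psi(0)=0$.

Fix a unit vector $e$, and choose $t_m\downarrow0$ such that $\psi(t_mre)/t_m$ converges locally uniformly to a Lipschitz function $g(r)$. Apply (4.2) with $\rho=t_mre$ at a point $h$ where $\psi$ is differentiable. The parameter $s$ tends to $s_h=(1+e\cdot v(h))/2$, so

$$r\,\partial_e\psi(h)=g(rs_h)-g(-r(1-s_h)),\qquad r>0.$$

The number $s_h$ can be arbitrarily close to $1$ or to $0$, for $h$ near small multiples of $\pm e$. Hence $g$ is linear on each half-line. It follows that $\partial_e\psi=a_e+b_e\partial_e\omega$ almost everywhere, and integration over $\mathbb T^d$ gives $a_e=0$. The functions $\partial_i\omega$ are linearly independent, so comparing the coordinate directions with the diagonal one shows that all $b_{e_i}$ are equal. This proves the claim.

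*Step 2: duality.* Choose $l,l'$ very close to $0$ with $\omega(l')=2\omega(l)$. Adding to $\nu_1$ and $\nu_0$ the positive and negative parts of a multiple of $2[l]-[l']$, we may assume that $\nu_1-\nu_0$ also has zero mass.

On the finitely supported measures of zero mass on $\mathbb T^d_*$, consider the seminorm

$$\inf\Big\{\sum_ic_i|\rho_i|:\ \nu=\sum_ic_i([k_i]-[h_i]),\ c_i>0,\ (h_i,k_i)\text{ links}\Big\}.$$

A functional of norm at most one which vanishes on all moves is given by a function satisfying (4.2). By Step 1 it vanishes on $\nu_1-\nu_0$. By the Hahn–Banach theorem, $\nu_1-\nu_0$ is a combination of moves plus a sum $\sum c_i([k_i]-[h_i])$ with $\sum c_i|\rho_i|<\delta/2$. Subdividing the links, we may assume $|\rho_i|<\delta$.

Now add $\sum c_i[p_i]$ to $\nu_0$ and $\sum c_i[p_i']$ to $\nu_1$. The difference becomes a combination of moves. The coefficients can be taken positive, because the opposite of a move is a move. ∎

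### 4.2. Construction of the network

Let $\mathsf m$ be a finitely supported probability measure on $\mathbb T^d_*$. An action vector $n$ *$\delta$-represents* $\mathsf m$ if there are distinct reservoirs $j(h)$, one for each atom $h$, such that $|k_{j(h)}-h|<\delta$ and

$$\sum_h\big|\omega_{j(h)}n_{j(h)}-\mathsf m(\{h\})\big|+\sum_{\text{other }j}\omega_jn_j<\delta .$$

**Proposition 4.3.** *Assume (NL). Let $\mathsf m_0,\mathsf m_1$ be finitely supported probability measures on $\mathbb T^d_*$, and let $0<\delta<1$. There are a nonresonant network, with collisions numbered $q=1,\dots,\bar q$, and action vectors $n^0,\dots,n^{\bar q}$ such that:*

1. *$n^{q-1}$ is ready for $q$, and $n^q=\mathcal T_qn^{q-1}$;*
2. *the wave $q_4$ belongs to no collision preceding $q$;*
3. *$n^0$ $\delta$-represents $\mathsf m_0$, and $n^{\bar q}$ $\delta$-represents $\mathsf m_1$;*
4. *$n^0_j>0$ only if $k_j$ is at distance less than $\delta$ from $\operatorname{supp}\mathsf m_0\cup\{0\}$.*

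*Proof.* Apply Lemma 4.2 to $\nu_i=\mathsf m_i/\omega$, with $\delta/4$ in place of $\delta$. Write $\nu_i'=\nu_i+\pi_i$, and let $c_1,c_2,\dots$ be the coefficients of the moves. The reservoirs are the points in the supports of $\nu_0'$, of $\nu_1'$ and of the moves. We attach two kinds of trees to them. The constants $\Theta>1$, $\eta>0$ and $r\in\mathbb N$ will be chosen afterwards.

*Filling chains.* For each reservoir $h\notin\operatorname{supp}\nu_0'$, choose a chain of links $(l_0,l_1),\dots,(l_{m-1},l_m)$ of length less than $\delta$, with $|l_0|<\delta$, $l_m=h$ and $v(l_i)\ne v(l_{i+1})$. All its waves except $h$ are new. The $i$-th link gives the collision $(p,l_i;p',l_{i+1})$. The initial actions are $\Theta\eta$ for each $p$, $\eta$ for each $p'$ and for $l_0$, and $0$ for $l_1,\dots,l_m$. Performed in order, these collisions bring the action $\eta$ to $h$.

*Devices.* Consider one of the moves, $[h_3]+[h_4]-[h_1]-[h_2]$, with coefficient $c$. Here $(h_1,h_3)$ is a link with soft waves $h_2,h_4$. Choose $l_1$ very close to $h_1$, and let $l_2,l_4$ be the soft waves of the link $(l_1,h_3)$. We can arrange that

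$$v(l_1)\ne v(h_3),\qquad v(l_i)\ne v(h_i)\quad(i=1,2,4).$$

Indeed, $v(l_2)$ and $v(l_4)$ are analytic functions of $l_1$. They are not locally constant, since their moduli are less than $1$ and tend to $1$ as $l_1\to h_3$.

The device consists of the following four collisions, in this order. The waves $l_1,l_2,l_4$ are new and initially empty. In each row, $p$ and $p'$ are new waves, namely the soft waves of the link in that row.

| link | collision | initial action of $p$ | initial action of $p'$ |
|---|---|---|---|
| $(h_1,l_1)$ | $(h_1,p;\,p',l_1)$ | $(1+1/r)\,c/r$ | $c/r$ |
| $(h_2,l_2)$ | $(h_2,p;\,p',l_2)$ | $c/r$ | $c/r$ |
| $(l_1,h_3)$ | $(l_1,l_2;\,h_3,l_4)$ | – | – |
| $(l_4,h_4)$ | $(p,l_4;\,h_4,p')$ | $2c/r$ | $0$ |

The device changes the reservoirs by $c/r$ times the move. It takes a further action $c/r^2$ from $h_1$ and leaves it in $l_1$.

We use $r$ copies of each device, with the same wave vectors and sharing only the reservoirs. The total action in the waves $p,p'$ of all copies is at most $6\sum c_i$, both initially and at the end. We choose each $l_1$ so close to $h_1$ that these waves have $|k|<\delta$ and total energy less than $\delta/4$. This choice does not depend on $r$. Conditions (N1)–(N3) hold: the chains are paths and the devices are stars.

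*Choice of the constants.* Consider first the network with one copy of each device. By Lemmas 3.3 and 4.1, an arbitrarily small displacement of its wave vectors makes every $g_q$ nonzero. Fix $\Theta>1$ larger than all the ratios $\gamma_q^2/(4g_q^2)$.

Give each reservoir $h\in\operatorname{supp}\nu_0'$ the initial action $\nu_0'(\{h\})+\eta$. Choose $\eta$ so small that the energies proportional to $\eta$, in the chains and in the reservoirs, add up to less than $\delta/4$.

Perform the filling chains first. Then perform $r$ rounds, each using one copy of every device. During the rounds, the actions of the reservoirs have the form

$$(1-s)\nu_0'+s\nu_1'+\eta+O(1/r),\qquad0\le s\le1.$$

For large $r$ they exceed $\eta/2$. In each collision of a device, the first or the third wave is a reservoir, while the second wave has action $O(1/r)$. So all these collisions are ready. Those of the chains are ready by the choice of $\Theta$. The total action left in the waves $l_1$ of the devices is $O(1/r)$, so claims 1–4 hold for large $r$.

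Finally, Lemma 3.3 makes the full network nonresonant by a further arbitrarily small displacement. This preserves all the strict inequalities. ∎

## 5. Dynamics of the normal form equation

In this section we fix $M>1$ and a network given by Proposition 4.3.

### 5.1. Chirped waves

We look for solutions of (3.7) of the form

$$a_j=b_j\,e^{i\phi_j(X-v_j\tau)},\qquad\phi_j(Y)=\tfrac12Y\cdot B_jY+\xi_j\cdot Y,\tag{5.1}$$

where the $B_j$ are real symmetric matrices, $\xi_j\in\mathbb R^d$, and $\phi_j=0$ for the reservoirs.

**Lemma 5.1.** *There are nonzero numbers $\lambda_q$, as small as we wish, with the following property. For any real numbers $\tau_q$, the $\phi_j$ can be chosen so that*

$$\sum_j\sigma_{qj}\phi_j(X-v_j\tau)=\Phi_q(\tau):=\lambda_q\Big(\frac{\tau^2}2-\tau_q\tau\Big)\qquad\text{for all }q .$$

*Proof.* The conditions are

$$\sum_j\sigma_{qj}B_j=0,\qquad\sum_j\sigma_{qj}B_jv_j=0,\tag{5.2}$$

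$$\sum_j\sigma_{qj}\xi_j=0,\qquad\sum_j\sigma_{qj}\xi_j\cdot v_j=\lambda_q\tau_q,\tag{5.3}$$

with $\lambda_q=\sum_j\sigma_{qj}v_j\cdot B_jv_j$. Suppose that the data of two waves of $q$ are prescribed. Since the other two waves $l,l'$ have different velocities, the equations for $q$ can be solved for them.

We can therefore solve the equations along each tree, starting from any collision. At each further collision at most two waves are prescribed: the edge through which we arrive, and a reservoir.

Under (5.2) we have $\lambda_q=\sum_j\sigma_{qj}(v_j-v_l)\cdot B_j(v_j-v_{l'})$. Start from $q$ and prescribe zero for one wave, which is the reservoir if there is one. For a second wave $j$, prescribe $B_j$ with $(v_j-v_l)\cdot B_j(v_j-v_{l'})\ne0$. This shows that $\lambda_q$ is a nonzero linear form on the space of solutions of (5.2). Choose a solution outside the kernels of these finitely many forms, multiply it by a small number, and solve (5.3). ∎

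With $w=0$ and $b=b(\tau)$, system (3.7) reduces exactly to

$$i\dot b_j=\frac{\partial}{\partial\bar b_j}\Big(Z(n)+2\sum_q\operatorname{Re}W_q\Big),\qquad W_q=g_qe^{i\Phi_q(\tau)}b_{q_1}b_{q_2}\bar b_{q_3}\bar b_{q_4}.\tag{5.4}$$

The actions satisfy

$$\dot n_j=-2\sum_q\sigma_{qj}\operatorname{Im}W_q .\tag{5.5}$$

In particular $\sum\omega_jn_j$ is conserved and all solutions are global. The collision $q$ is resonant only around the time $\tau_q$.

### 5.2. A single collision

**Lemma 5.2.** *Let $n$ be ready for $q$, and keep only the term $W_q$ in the sum in (5.4). There are $C,\lambda_*>0$, locally uniform in $n$, with the following property. If $0<|\lambda_q|<\lambda_*$ and the actions $n(\tau)$ of a solution tend to $n$ as $\tau\to-\infty$, then*

$$\limsup_{\tau\to+\infty}|n(\tau)-\mathcal T_qn|\le C|\lambda_q| .$$

*Proof.* Label the waves of $q$ by $1,\dots,4$, drop the index $q$, and move $\tau_q$ to $0$. By (5.5), $n_j(\tau)=n_j-\sigma_jJ(\tau)$, where $J=|b_4|^2\in[0,n_2]$. Replace $b_4$ by $e^{-i\Phi}b_4$ and factor out the phase symmetries. Since $b_1,b_3\ne0$ and $|b_2|^2+|b_4|^2=n_2$, the reduced phase space is a smooth sphere, with height $J$ and longitude $\theta=\arg(b_1b_2\bar b_3\bar b_4)$. The reduced Hamiltonian is the smooth function

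$$\lambda\tau J+\mathsf K,\qquad\mathsf K=Z(n-\sigma J)+2g\,F(J)G(J)\cos\theta,$$

where $F=\sqrt{J(n_3+J)}$ and $G=\sqrt{(n_1-J)(n_2-J)}$. We may assume $\lambda>0$. Otherwise we change the signs of the Hamiltonian and of the symplectic form, which does not affect readiness.

The functions $F$ and $G$ are concave, and

$$F'\ge\max\Big(1,\tfrac12\sqrt{n_3/n_2}\Big),\qquad-G'\ge\max\Big(1,\tfrac12\sqrt{n_1/n_2}\Big).$$

Thus $(FG)''\le2F'G'\le-\sqrt{\max(n_1,n_3)/n_2}$. By readiness, $Z(n-\sigma J)+2|g|FG$ has negative second derivative in $J$. Its slope is $+\infty$ at $0$ and $-\infty$ at $n_2$.

Consequently, for every $s\in[-\frac\pi2,\frac\pi2]$, the function $\mathsf K_s=J\sin s+\mathsf K\cos s$ has a unique maximum point $z_*(s)$ on the sphere, and this maximum is nondegenerate. The point $z_*(s)$ depends smoothly on $s$. It moves along a meridian from the pole $J=0$ to the pole $J=n_2$. We work in a chart containing this meridian.

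Put $\lambda\tau=\tan s$ and introduce a new time by $d\tau'=d\tau/\cos s$. The equations become

$$\dot z=X_s(z),\qquad\dot s=\lambda\cos^3s,$$

where $X_s$ is the Hamiltonian vector field of $\mathsf K_s$. Let $z_1(s)=dX_s(z_*)^{-1}z_*'(s)$ and $y=z-z_*-\dot s\,z_1$. Since $\ddot s=O(\lambda\dot s)$, for small $y$ we have

$$\dot y=X_s(z_*+y)+O\big(\dot s(|y|+\lambda)\big).$$

The function $E=\mathsf K_s(z_*)-\mathsf K_s(z_*+y)$ is comparable to $|y|^2$. It satisfies $\nabla_yE=O(|y|)$ and $\partial_sE=O(|y|^2)$, and it is constant along $X_s$. Hence $dE/ds\le C(E+\lambda^2)$.

By assumption $E\to0$ as $s\to-\pi/2$. Gronwall's lemma and a continuity argument give $|y|\le C\lambda$ for all $s$. Letting $s\to\pi/2$ proves the lemma. ∎

### 5.3. The whole network

Choose $\tau_q=qR$ and $T_1=(\bar q+1)R$, with $R$ large. Let $b$ solve (5.4) with $b_j(0)=\sqrt{n_j^0}$. The next lemma, proved in Appendix A, says that a collision has little effect away from its own time.

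**Lemma 5.3.** *Fix the $\lambda_q$. If an interval $I\subset[0,MT_1]$ is at distance at least $S\ge2$ from $\tau_q$, then $|\int_I\operatorname{Im}W_q\,d\tau|\le CS^{-1}\log S$, with $C$ independent of $R\ge1$, $S$ and $I$.*

**Corollary 5.4.** *If the $\lambda_q$ are small enough, and $R$ is then large enough, the actions of $b(\tau)$ $\delta$-represent $\mathsf m_1$ for all $\tau\in[T_1,MT_1]$.*

*Proof.* Fix the $\lambda_q$ and take any sequence $R\to\infty$. Along a subsequence, the numbers $e^{i\Phi_q(\tau_q)}$ converge, and the functions $b(\tau_q+\cdot)$ converge locally uniformly to functions $b^q$. On bounded intervals around $\tau_q$ we have $|\Phi_{q'}'|\to\infty$ for $q'\ne q$. An integration by parts then shows that $b^q$ solves the system of Lemma 5.2, up to a constant added to $\Phi_q$.

By (5.5) and Lemma 5.3, the actions of $b^q$ have limits $n^q_\pm$ at $\pm\infty$, with $n^1_-=n^0$ and $n^{q+1}_-=n^q_+$. For the same reason the actions of $b$ converge to $n^{\bar q}_+$ uniformly on $[T_1,MT_1]$.

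The wave $q_4$ is initially empty and belongs to no earlier collision, so the corresponding component of $n^q_-$ is exactly zero. The other conditions of readiness are open. By induction, Lemma 5.2 gives $n_+^q=n^q+O(\max_{q'}|\lambda_{q'}|)$. ∎

### 5.4. Periodic solutions

The functions (5.1) are not periodic, so we cut them off on a large cell.

**Proposition 5.5.** *There are $L>0$ and a smooth solution $(a,w)$ of (3.7) on $[0,MT_1]\times(\mathbb R/L\mathbb Z)^d$ such that:*

1. *at $\tau=0$ we have $w=0$ and $|a_j|^2\le n_j^0$, and $a_j\equiv\sqrt{n_j^0}$ for the reservoirs;*
2. *$\sum_j\omega_j|a_j|^2\le2$ everywhere;*
3. *for $X$ in a cube of relative volume larger than $1-\delta$, and for $T_1\le\tau\le MT_1$, the actions of $a(\tau,X)$ $\delta$-represent $\mathsf m_1$, with the same reservoirs $j(h)$ as $n^{\bar q}$.*

*Proof.* Let $0\le\chi\le1$ be smooth, compactly supported in $(0,1)^d$, and equal to $1$ on a cube of volume larger than $1-\delta$. Insert (5.1) into (3.7) and put $X=LY$. We obtain

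$$i(\partial_\tau+L^{-1}v_j\cdot\nabla_Y)b_j=F_j(\tau,b)+\alpha\omega_j(w+\bar w)b_j,\qquad i\partial_\tau w=L^{-1}|D_Y|\Big(w+\frac\alpha2\sum_j\omega_j|b_j|^2\Big),$$

where $F_j$ is the right-hand side of (5.4). We solve this system for $Y\in(\mathbb R/\mathbb Z)^d$. The initial data are $w=0$, $b_j=\sqrt{n^0_j}$ for the reservoirs, and $b_j=\chi\sqrt{n_j^0}$ for the other waves.

Let $M_j$ be the Fourier multiplier $|\xi|/(|\xi|-v_j\cdot\xi)$, set equal to $0$ at $\xi=0$. It is bounded because $|v_j|<1$. We have $(\partial_\tau+L^{-1}v_j\cdot\nabla_Y)|b_j|^2=2\operatorname{Im}(\bar b_jF_j)$. Hence, in terms of $\tilde w=w+\frac\alpha2\sum\omega_jM_j|b_j|^2$, the second equation reads

$$\partial_\tau\tilde w=-iL^{-1}|D_Y|\tilde w+\alpha\sum_j\omega_jM_j\operatorname{Im}(\bar b_jF_j).$$

The system for $(b,\tilde w)$ is semilinear in the algebra of absolutely convergent Fourier series. Its linear part generates isometries, and its nonlinearity is polynomial and independent of $L$.

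For $L^{-1}=0$ we have $w=0$, and $b$ solves (5.4) for each $Y$. This solution is smooth and global, and it solves the system for finite $L$ up to an error $O(L^{-1})$. By Gronwall's lemma, for large $L$ the exact solution exists on $[0,MT_1]$ and stays $O(L^{-1})$-close to it. It is smooth, since its derivatives satisfy linear equations. Claims 2 and 3 follow from the conservation of $\sum\omega_jn_j$ in (5.4) and from Corollary 5.4.

By (N1), the amplitudes of the waves which are not reservoirs satisfy $|(\partial_\tau+L^{-1}v_j\cdot\nabla_Y)b_j|\le C\sum_l|b_l|$, where the sum runs over the same waves. Their joint support thus spreads with speed at most $L^{-1}$. For large $L$ they vanish near the boundary of the cell throughout $[0,MT_1]$. Since $\phi_j=0$ for the reservoirs, (5.1) on $[0,L]^d$ extends to a smooth periodic solution of (3.7). ∎

## 6. Approximation results

Fix the solution $(a,w)$ of Proposition 5.5. From now on constants may depend on it, but not on $\epsilon$ or $\Lambda$. Let $e_0$ be the mean value of $\sum\omega_j|a_j(0,\cdot)|^2$, so that $|e_0-1|<\delta$. Define $\mu>0$ by $\epsilon=e_0\mu^2$. The hypothesis on $\Lambda$ gives $N_i^{-1}=O(\mu^3)$.

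Choose $\tilde k_j\in\Lambda^*$ with $\tilde k_j=k_j+O(\mu^3)$ and $\sum_j\sigma_{qj}\tilde k_j=0$ for all $q$. To do so, first round the wave vectors of the waves which are never the fourth wave of a collision. Then define the $\tilde k_{q_4}$ in increasing order of $q$, which is possible by Proposition 4.3(2).

Choose also $\mu_i\in(L/N_i)\mathbb Z$ with $\mu_i=\mu^2+O(\mu^3)$, and put $X=(\mu_ix_i)_i$ and $\tau=\mu^2t$. An $L$-periodic function of $X$ is then a function on $\Lambda$. Define

$$A_j=\sqrt{\omega_j/2}\;a_j(\tau,X)\,e^{i(\tilde k_j\cdot x-\omega_jt)},\qquad u_1=\sum_jA_j,\qquad Q_1=u_1+\bar u_1 .$$

We use the weight $\vartheta(k)=\omega(k)^{2/3}+\mu$ and the norm $\|g\|_*=\|\vartheta(D)^{-1}g\|$.

**Proposition 6.1.** *For every $C_1$ there is $C_2$ such that, for small $\mu$, each solution of (2.2) with $\|u(0)-\mu u_1(0)\|_*\le C_1\mu^2$ exists for $0\le t\le MT_1\mu^{-2}$ and satisfies there*

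$$\|u(t)-\mu u_1(t)\|\le C_2\mu^2 .$$

*Proof.* We construct $u_a=\mu u_1+\mu^2(w+u_2)+\mu^3u_3$ such that

$$\Big\|i\dot u_a-\omega(D)\Big(u_a+\tfrac12f(u_a+\bar u_a)\Big)\Big\|_*\le C\mu^4.\tag{6.1}$$

A *packet* is a function $\Pi=F(\tau,X)\exp\big(i\sum_jm_j(\tilde k_j\cdot x-\omega_jt)\big)$, with $m\in\mathbb Z^{\mathcal J}$ and $F$ smooth, periodic and independent of $\mu$. Its *type* is $(K,\Omega)=\sum m_j\zeta_j$. The Fourier mode $\xi$ of $F$ has wave vector $K+\mu^2\xi+O(\mu^3(1+|\xi|))$, and the modes with $|\xi|>\mu^{-1/2}$ contribute $O(\mu^\infty)$. Hence, if $K\ne0$, we have $\|\Pi\|_*\le C$ and

$$\omega(D)\Pi=\big(\omega(K)-i\mu^2v(K)\cdot\nabla_X\big)\Pi+O(\mu^3)\quad\text{in }\|\cdot\|_*,\tag{6.2}$$

where $\nabla_X$ acts on $F$ only. If $m=0$, we have instead

$$\omega(D)\Pi=\mu^2|D_X|F+O(\mu^2)\quad\text{in }\|\cdot\|_*.\tag{6.3}$$

Suppose that $f$ contains a packet $\Pi$ with $K\ne0$ and $\Omega\ne\omega(K)$. By (6.2), adding

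$$\frac{\omega(K)}{2(\Omega-\omega(K))}\,\Pi\tag{6.4}$$

to $u$ cancels its contribution to (6.1), up to a relative error $O(\mu^2)$. Treating $\Pi$ and $\bar\Pi$ in this way adds $-\mathcal G(K,\Omega)(\Pi+\bar\Pi)$ to $Q$.

At order $\mu^2$, $f$ equals $\alpha Q_1^2$. The part $2\alpha\sum|A_j|^2$ is cancelled by $w$, thanks to (6.3) and the second equation of (3.7). The other packets have $K\ne0$ and $|\Omega|\ne\omega(K)$, by (R1) and Lemma 3.1. They define $u_2$ through (6.4).

At order $\mu^3$, $f$ equals $2\alpha Q_1(w+\bar w+u_2+\bar u_2)+\beta Q_1^3$. All its packets have $K\ne0$. By (R2), those with $\Omega=\omega(K)$ have one of the types $\zeta_j$. Expanding the products, the packets of type $\zeta_j$ add up to

$$2\alpha(w+\bar w)A_j+\sum_lT_{jl}|A_l|^2A_j+\sum_q\Gamma_q\frac{\partial}{\partial\bar A_j}\,2\operatorname{Re}(A_{q_1}A_{q_2}\bar A_{q_3}\bar A_{q_4}).$$

By the first equation of (3.7), $\omega_j/2$ times this expression equals $i(\partial_\tau+v_j\cdot\nabla_X)A_j$, where the derivatives act on the envelope. By (6.2) it is cancelled by the contribution of $\mu u_1$. The remaining packets define $u_3$ through (6.4).

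The rest of $f$ is $O(\mu^4)$ in $\|\cdot\|$, and $\omega/\vartheta$ is bounded. This proves (6.1). Since $w(0)=0$, we also have $\|u(0)-u_a(0)\|_*\le C\mu^2$. Appendix B deduces from these two facts that $\|u-u_a\|_*\le C\mu^2$ on the whole interval. ∎

**Proof of Theorem 2.2.** Since $\delta$ is arbitrary, it suffices to obtain errors $O(\delta)$ with absolute constants, for $\delta<1/2$. We may assume that $\mathsf m_0$ and $\mathsf m_1$ are finitely supported in $\mathbb T^d_*$. Apply Propositions 4.3 and 5.5.

Let $u_1^\flat$ be obtained from $u_1(0)$ by discarding the envelope modes with $|\xi|>\mu^{-1/2}$. For small $\mu$, the Fourier supports of its summands are disjoint and do not contain $0$. The datum $u(0)=s\mu u_1^\flat$ has specific energy $s^2e_0\mu^2+O(\mu^3)$. We choose $s=1+O(\mu)$ so that this equals $\epsilon$.

Proposition 6.1 applies and gives (2.3), with $T=e_0T_1$. By Parseval's identity it also gives

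$$\operatorname{dist}\Big(\mathsf e(t),\ \sum_j\omega_j\Big(L^{-d}\!\int|a_j(\tau,X)|^2dX\Big)[k_j]\Big)\to0\qquad\text{as }\epsilon\to0,$$

uniformly in $\Lambda$ and in $0\le t\le MT/\epsilon$. By Proposition 5.5, the second measure is $O(\delta)$-close to $\mathsf m_0$ at $\tau=0$, and to $\mathsf m_1$ for $T_1\le\tau\le MT_1$. ∎

**Proof of Theorem 2.1.** Take distinct points $h_1,\dots,h_r\in\mathbb T^d_*$ which become equidistributed as $r\to\infty$, and independent uniform phases $\theta_l$. Consider the random field

$$Q_y=\sqrt{\frac2r}\sum_{l=1}^r\cos(h_l\cdot y+\theta_l),\qquad P_y=\sqrt{\frac2r}\sum_{l=1}^r\frac{\sin(h_l\cdot y+\theta_l)}{\omega(h_l)}.\tag{6.5}$$

The variables $Q_y$ and $P_{y+e_i}-P_y$ are sums of independent centred terms of size $O(r^{-1/2})$. Their covariances converge to those of the harmonic Gibbs state. By the central limit theorem we can fix $r$ so that the expectation of each $F\in\mathcal F$ under (6.5) is within $\delta/2$ of $\langle F\rangle$. We also require that $\mathsf m_1=r^{-1}\sum[h_l]$ is within $\delta/2$ of $\mathrm{Leb}$.

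Let $\mathsf m_0=[h_0]$ with $0<|h_0|<\delta/2$. Repeat the previous proof with an accuracy $\delta'\ll\delta$. This gives (2.3) and claim 2.

By Proposition 4.3(4), the Fourier support of $u(0)$ lies in $\{|k|<\delta\}$. The envelope of the reservoir $j(h_0)$ is initially constant. This reservoir is therefore a single mode, with specific energy $(1+O(\delta'))\epsilon$. This is claim 1.

For claim 3, note that $Q$ and the differences of $P$ are obtained from $u$ and $\bar u$ by bounded Fourier multipliers, smooth away from $0$. For $T_1\le\tau\le MT_1$, the waves other than the $j(h_l)$ have mean energy $O(\delta')$. By Parseval's identity, discarding them changes $\overline F$ by $O(\sqrt{\delta'})+o(1)$ as $\epsilon\to0$. Outside a fraction $\delta'$ of the cell, each wave $j(h_l)$ has energy $1/r+O(\delta')$.

Finally, as $x$ runs over $\Lambda$, the points $(X,\tilde k_{j(h_1)}\cdot x,\dots,\tilde k_{j(h_r)}\cdot x)$ become equidistributed in $(\mathbb R/L\mathbb Z)^d\times\mathbb T^r$ as $\epsilon\to0$. Indeed, by (R1), each nontrivial character of this torus gives a nontrivial character of $\Lambda$ for small $\epsilon$, and so has mean zero. Hence $\overline F(t)$ is within $\delta/2$ of the expectation of $F$ under (6.5), if first $\delta'$ and then $\epsilon$ are small enough. The estimate is uniform in $t$, because the envelopes are continuous on a compact set. ∎

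## Appendix A. Proof of Lemma 5.3

The functions $b$ and $\dot b$ are bounded independently of $R$. Since $\operatorname{Re}W_q$ Poisson-commutes with itself, (5.4) gives

$$\Phi_q'\operatorname{Im}W_q=-\frac{d}{d\tau}\operatorname{Re}W_q+\sum_\Psi e^{i\Psi(\tau)}F_\Psi(b).\tag{A.1}$$

Here the $F_\Psi$ are fixed polynomials in $b,\bar b$. Each $\Psi$ is either $\pm\Phi_q$ or $\pm\Phi_q\pm\Phi_{q'}$ with $q'\ne q$.

We claim that for every interval $I'\subset[0,MT_1]$,

$$\Big|\int_{I'}e^{i\Psi}F_\Psi(b)\,d\tau\Big|\le C\log(2+|I'|).\tag{A.2}$$

If $\Psi''\ne0$, remove a unit interval around the stationary point $\tau_*$ and integrate by parts, using $|\Psi'|=|\Psi''||\tau-\tau_*|$. If $\Psi''=0$, then $|\Psi'|=|\lambda_q||\tau_q-\tau_{q'}|\ge|\lambda_q|R$. An integration by parts bounds the integral by $C(1+|I'|)/R$, which is bounded because $|I'|\le M(\bar q+1)R$.

Now divide (A.1) by $\Phi_q'=\lambda_q(\tau-\tau_q)$ and integrate over $I$. The first term contributes $O(1/S)$, after an integration by parts. For the others, split $I$ into the pieces where $2^l\le|\tau-\tau_q|\le2^{l+1}$. By (A.2) and the second mean value theorem, each piece contributes $O(l\,2^{-l})$. The sum is $O(S^{-1}\log S)$. ∎

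## Appendix B. The error estimate in Proposition 6.1

Write $u=u_a+\mu^2\vartheta(D)z$ and $E=\vartheta(D)(z+\bar z)$, so that $\|z(0)\|\le C$. We must show that $\|z\|$ remains bounded. As long as $\mu\|z\|\le1$, (2.2) and (6.1) give

$$i\dot z=\omega(D)z+\alpha\,\frac{\omega}{\vartheta}(D)\Big(\mu Q_1E+\frac{\mu^2}2E^2\Big)+\mu^2G,\qquad\|G\|\le C(1+\|z\|).\tag{B.1}$$

We absorb in $G$ the contribution of the envelope modes of $Q_1$ with $|\xi|>\mu^{-1/2}$. The rest of $Q_1$ can be written as

$$\sum_\iota c_\iota(t)e^{i(K_\iota\cdot x-\Omega_\iota t)},\qquad|\Omega_\iota|=\omega(K_\iota),\qquad\sum_\iota|c_\iota|\le C,\qquad\sum_\iota|\dot c_\iota|\le C\mu^2 .$$

Each $(K_\iota,\Omega_\iota)$ is within $C\mu^{3/2}$ of its *carrier*, which is one of the $\pm\zeta_j$.

Put $y_k^+=e^{i\omega(k)t}\hat z(k)$ and $y_k^-=\overline{y^+_{-k}}$, with the $\ell^1$ norm. In these variables the term of (B.1) containing $Q_1$ becomes

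$$(\mathcal Ly)_k^\kappa=-i\kappa\alpha\mu\frac{\omega(k)}{\vartheta(k)}\sum_{\iota,\kappa'}c_\iota\,\vartheta(l)\,y_l^{\kappa'}e^{i\varphi t},\qquad l=k-K_\iota,\quad\varphi=\kappa\omega(k)-\Omega_\iota-\kappa'\omega(l),$$

where $\kappa,\kappa'=\pm$. Note that $\|\mathcal L\|\le C\mu$.

**Lemma B.1.** *If $\dot y=\mathcal Ly+\mu^2G$ and $\mu$ is small, then $\|y(t)\|\le C\mathcal A(t)$, where*

$$\mathcal A(t)=\|y(0)\|+\mu^2\int_0^t(\|y\|+\|G\|)\,dt' .$$

*Proof.* Fix a small $\eta_0>0$, depending only on the network. Call $k$ low if $\omega(k)<\eta_0$, and high otherwise. In each term of $\mathcal L$, at most one of $k,l$ is low. We integrate the equation from $0$ to $t$.

*High $k$.* The terms with $\omega(l)\le\mu^{3/2}$ have $\vartheta(l)\le2\mu$, so they contribute at most $C\mathcal A$. In the other terms $|\varphi|\ge c\,\omega(l)$ by (3.2), and we integrate by parts. The new coefficient of $c_\iota y_l^{\kappa'}$ is at most $C\mu\vartheta(l)/\omega(l)\le C\mu^{1/2}$.

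When the derivative falls on $c_\iota$, or produces $\mu^2G$, the contribution is at most $C\mathcal A$. The same is true when it produces $(\mathcal Ly)_l$, because this term carries the factor $\mu\omega(l)/\vartheta(l)$. Thus

$$\|y^{\rm high}(t)\|\le C\mathcal A(t)+C\mu^{1/2}\|y(t)\|.\tag{B.2}$$

*Low $k$.* The terms with $k=0$ vanish. In the others $l$ is high and $|\varphi|\ge c\,\omega(k)$. After an integration by parts, the coefficient is at most $C\mu/\vartheta(k)\le C$. The boundary terms are at most $C(\|y(0)\|+\|y^{\rm high}(t)\|)$, and the terms with $\dot c_\iota$ or $G$ are at most $C\mathcal A$.

There remain the terms coming from $(\mathcal Ly)_l$. They are multiples of $c_\iota c_{\iota'}y_{l'}^{\kappa''}e^{i\varphi't}$, with coefficients at most $C\mu^2\vartheta(l')/\vartheta(k)$, where

$$l'=k-K_\iota-K_{\iota'},\qquad\varphi'=\kappa\omega(k)-\Omega_\iota-\Omega_{\iota'}-\kappa''\omega(l').$$

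If the two carriers are opposite, then $|l'-k|\le C\mu^{3/2}$. Hence $\vartheta(l')\le C\vartheta(k)$, and the contribution is at most $C\mathcal A$.

Otherwise the sum $(K,\Omega)$ of the carriers satisfies $|\Omega|\ne\omega(K)$, by Lemma 3.1 and (R1). For small $\eta_0$ this gives $|\varphi'|\ge c$. We integrate by parts once more and obtain coefficients at most $C\mu$. The boundary terms are at most $C\mu(\|y(0)\|+\|y(t)\|)$. The integrals are at most $C\mathcal A$, since $\|\mathcal L\|\le C\mu$. Thus

$$\|y^{\rm low}(t)\|\le C\mathcal A(t)+C\|y^{\rm high}(t)\|+C\mu\|y(t)\|.$$

Together with (B.2), this proves the lemma. ∎

We return to (B.1). Suppose that $\|y\|\le B$ on an interval $[0,t_*]\subset[0,MT_1\mu^{-2}]$. The term with $E^2$ is $\mu^2$ times a quadratic expression in $y$, whose coefficients are bounded by $C\omega(k)^{1/3}\vartheta(l)\vartheta(l')$, where $k=l+l'$.

The part in which one of $\omega(k),\omega(l),\omega(l')$ is at most $\eta$ has norm at most $C(\eta^{1/3}+\mu)B^2$. We choose $\eta=\eta(B)$ so that this is at most $1$ for small $\mu$.

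In the other part the phases are bounded away from zero, by (3.2). It is removed by a substitution $y=\tilde y+\mu^2\mathcal N_t(y,y)$, with $\mathcal N_t$ bilinear and of norm at most $C_\eta$. The substitution produces the new terms

$$\mu^2\big(\mathcal L\mathcal N_t(y,y)-\mathcal N_t(\dot y,y)-\mathcal N_t(y,\dot y)\big),$$

of norm at most $C_B\mu^3$. For $\mu<\mu_0(B)$ we therefore have

$$\dot{\tilde y}=\mathcal L\tilde y+\mu^2\tilde G,\qquad\|\tilde G\|\le C(1+\|\tilde y\|),\qquad\|y-\tilde y\|\le1,$$

with $C$ independent of $B$. Lemma B.1 and Gronwall's lemma give $\|y\|\le C_*$ on $[0,t_*]$, with $C_*$ independent of $B$. Taking $B=2C_*$, a continuity argument extends this bound to $[0,MT_1\mu^{-2}]$. ∎

## Appendix C. Proof of Proposition 2.3

Conservation of $H$ gives $\sum_k\mathcal E_k=\epsilon(1+O(A))$. We may therefore subtract a constant and assume that $\varphi$ vanishes near $0$. Put

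$$U(k,+)=\hat u(k),\quad U(k,-)=\overline{\hat u(-k)},\quad\Omega(k,\pm)=\pm\omega(k),\quad\psi(k,\pm)=\pm\omega(k)\varphi(\pm k).$$

By (2.2) and symmetrization,

$$\frac d{dt}\sum_k\varphi(k)\mathcal E_k=\frac{i\alpha}3\sum(\psi_1+\psi_2+\psi_3)U_1U_2U_3+O(A^2\epsilon),$$

where the sum runs over $k_1+k_2+k_3=0$ and all signs.

We claim that $|\psi_1+\psi_2+\psi_3|\le C|\Omega_1+\Omega_2+\Omega_3|$. The left-hand side vanishes if all the $k_i$ are small, so we may use (3.2). The claim is then clear if no $k_i$ is small. Let $k_3$ be small.

- If the first two signs agree, then $|\Omega_1+\Omega_2+\Omega_3|\ge c$.
- If they differ, then $\psi(k,+)+\psi(-k,-)=0$ shows that the left-hand side is $O(|k_3|)$, and (3.2) gives the claim.

We can thus integrate by parts in time, obtaining trilinear forms with bounded coefficients. We estimate one factor in $\ell^1$ and two in $\ell^2$. The boundary terms are $O(A\epsilon)$. Since $\|i\dot U-\Omega U\|_{\ell^1}\le CA^2$, the integral is $O(A^2\epsilon t)$. Division by $\epsilon$ concludes the proof. ∎
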